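\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\G}{\mathcal{G}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\V}{\mathbf{V}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\SB}{\mathrm{SB}}
\newcommand{\spe}{\mathrm{sp}}

\title{Stable birational types of $\A^1$-contractible varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{$\A^1$-homotopy theory, contractible varieties, stable rationality}
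\subjclass[2020]{Primary 14F42, 14E08}

\begin{document}
\begin{abstract}
We construct, in every sufficiently large dimension, a continuum of smooth affine $\A^1$-contractible complex varieties whose classes in the ring of stable birational types are algebraically independent. None of them becomes rational after multiplication by another variety. In particular the generalised van de Ven question has a negative answer, even for $\A^1$-contractible varieties.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A smooth complex variety $X$ is \textbf{$\A^1$-contractible} if it is isomorphic to a point in the homotopy category of Morel and Voevodsky \cite{MV}. The manifold $X(\C)$ is then contractible. Two varieties over a field $K$ are \textbf{stably birational} if they become birational after multiplication by affine spaces. The stable birational classes form a basis of a ring $\Z[\SB_K]$.

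The generalised van de Ven question asks whether a topologically contractible smooth complex variety is rational \cite[Section 1.2]{AO}. For surfaces this is a theorem of Gurjar and Shastri \cite{GS}. In higher dimensions there are large families of exotic $\A^1$-contractible varieties \cite{AD}, \cite{DF}, but these examples are stably rational. Our main result is Theorem \ref{main}. It gives a continuum of smooth affine $\A^1$-contractible varieties of the same dimension which generate a polynomial subring of $\Z[\SB_\C]$. Thus the $\A^1$-homotopy type of a point contains uncountably many stable birational types. The dimension is large, and we obtain no information about threefolds.

The closest earlier work is by Gong, Liang and Xu \cite{GLX}. They combine a retract rational torus with the motivic volume of Nicaise and Shinder \cite{NS}, and obtain a retract rational complex sixfold which is not stably rational. Our varieties are also stably birational to torus bundles, and the last step of our proof compares strata over a non-uniruled base as they do. The additional difficulty is to remove all the homotopy while keeping the obstruction.

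We first prove that a smooth affine variety with trivial motive and a suitable polynomial parametrisation is stably birational to an $\A^1$-contractible one (Theorem \ref{criterion}). We apply this to a bundle of four tori of the kind used by Swan \cite{Sw} (Theorem \ref{model}). The tori are replaced by varieties whose reduced motives are torsion of coprime orders, so that all mixed terms vanish. A similar use of coprime torsion occurs in \cite{GO}. The mixed terms do not vanish in $\Z[\SB]$, and this gives the obstruction (Proposition \ref{nonconstant}).

The base field is $\C$ unless another one is named. An \emph{affine bundle} is a torsor under a vector bundle. A \emph{prevariety} is a smooth irreducible scheme of finite type with affine diagonal. The complement of an affine open subset of a prevariety is a Cartier divisor. So a prevariety has an ample family of line bundles, and it carries an affine bundle with affine total space \cite[Proposition 4.4]{We}. We write $M(X)$ for Voevodsky's motive, $\widetilde M(X)$ for its reduced part and $\pi_1$ for $\pi_1^{\A^1}$.

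\section{Parametrised varieties and $\A^1$-contractibility}

The aim of this section is Theorem \ref{criterion}. We begin with the parametrisations that it requires, and with a way of attaching cones inside a stable birational class.

\subsection{Parametrisations}
In the next definition and in Lemmas \ref{basic} and \ref{repair} the base is any field $F$ of characteristic zero.

\begin{definition}
A dominant morphism of prevarieties is \emph{split} if the rational points of its generic fibre are Zariski dense. A prevariety $X$ is \emph{parametrised} if there is a split morphism $\A^n\to X$.
\end{definition}

Composites and products of split morphisms are split. The second part of the next lemma is the argument of Gromov and Winkelmann \cite{Gr}, \cite{Wi}.

\begin{lemma}\label{basic}
An affine bundle over a parametrised prevariety is parametrised. So is $\A^n\setminus Z$, if $Z$ is closed of codimension at least two.
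\end{lemma}
\begin{proof}
Affine bundles on affine space are trivial by the Quillen--Suslin theorem. For the second claim choose non-zero polynomials $f_i$ vanishing on $Z$ and independent of $x_i$. The flows $x_i\mapsto x_i+s_if_i(x)$ preserve $\A^n\setminus Z$. Apply them successively to a point where no $f_i$ vanishes. This gives a triangular birational morphism $\A^n\to\A^n\setminus Z$.
\end{proof}

For a prime divisor $Z$ let $\widehat\OO_Z$ be the completed local ring at its generic point, and let $\widehat K_Z$ be the fraction field of $\widehat\OO_Z$.

\begin{lemma}\label{repair}
Let $\rho:P\to X$ be split, and let $P\to\A^d$ be a smooth morphism whose generic fibre $P_\eta$ is parametrised. Suppose that for every prime divisor $Z\subset\A^d$ some point of $P_\eta(\widehat K_Z)$ has an image which extends to an $\widehat\OO_Z$-point of $X$. Then $X$ is parametrised.
\end{lemma}
\begin{proof}
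A parametrisation of $P_\eta$, followed by $\rho$, spreads out to a split morphism $r:\Omega\times\A^n\to X$ with $\Omega\subset\A^d$ open and dense. Let $Z$ be one of the finitely many divisors outside $\Omega$. The points in the hypothesis form a non-empty open set for the valuation topology, so they are Zariski dense. Hence one of them lies in the domain of a rational section of the parametrisation. By approximation we find $e_Z\in F(\A^d)^n$ such that $r(x,e_Z(x))$ extends over the generic point of $Z$.

Choose an affine chart of $X$ containing this extension. The coordinates of $r$ in the chart are rational functions which are regular at $e_Z$, with integral values. Let $f_Z$ be an equation of $Z$. For large $N$ it follows that $r(x,e_Z(x)+f_Z(x)^Ne')$ extends to $\Omega_Z\times\A^n$, where $\Omega_Z$ is a neighbourhood of the generic point of $Z$. After shrinking the $\Omega_Z$, the substitutions $e=e_Z+f_Z^Ne'$ define an affine bundle over $\Omega\cup\bigcup\Omega_Z$ with a split morphism to $X$. Now apply Lemma \ref{basic}.
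\end{proof}

\begin{lemma}\label{torsor}
Let $X$ be parametrised. Let $X'\to X$ be the $\Gm^k$-torsor defined by $k$ line bundles which are linearly independent in $\mathrm{Pic}(X)/q$ for every prime $q$. Then $X'$ is parametrised.
\end{lemma}
\begin{proof}
Let $r:\A^n\to X$ be split, with a section $s$ over an affine open set $U$. Lift $r$ to $r':\A^n\to X'$. The trivialisation $r's$ has a divisor $\sum_{j=1}^d a_jZ_j$, where $a_j\in\Z^k$ and the $Z_j$ are the components of $X\setminus U$. By hypothesis the $a_j$ generate $\Z^k$. Hence
$$\Gm^d\times\A^n\to X',\qquad (u,e)\mapsto \Big(\prod u_j^{-a_j}\Big)\cdot r'(e)$$
is split. Let $\gamma$ be a formal arc transversal to $Z_j$ at a general point. The image of $e=s(\gamma(u_j))$ extends over $u_j=0$, so Lemma \ref{repair} applies.
\end{proof}

\subsection{Dilatations and cones}
The following construction is an affine modification in the sense of \cite{KZ}.

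\begin{lemma}\label{dil}
Let $S$ be a smooth affine variety and $S^\circ=\{h\neq0\}$ a non-empty open set. Let $Y\to S^\circ$ be a smooth morphism of affine varieties with a section $o$ whose normal bundle is trivial. Then $(Y,o)$ extends to a smooth affine $S$-scheme $Y^+$ with a section, with the following properties.
\begin{enumerate}
\item $Y^+$ is a trivial affine space bundle over $\{h=0\}$, and $\OO(Y^+)$ is generated over $\OO(S)$ by finitely many functions vanishing on $o$.
\item $Y/S^\circ\to Y^+/S$ is an $\A^1$-weak equivalence. This remains true after base change to any smooth variety over $S$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose generators $x_i,y_j$ of $\OO(Y)$ over $\OO(S^\circ)$, vanishing on $o$, such that the $x_i$ give a basis of the conormal bundle and the $y_j$ vanish to order two. There are relations $F_j=y_j-q_j(x,y)$ with $q_j$ of order at least two. They define $Y$ on an open set $\{G\ne0\}$ with $G\in1+(x,y)$. Put $x=h^Nx'$ and $y=h^Ny'$. For large $N$ we have $h^{-N}F_j\equiv y_j'$ and $G\equiv1$ modulo $h$. So the closure $Y^+$ of $Y$ in the new coordinates is smooth and satisfies (1).

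The pointed space $Y^+$ over $S$ is contractible over $\{h=0\}$. By the localisation theorem \cite[Section 3, Theorem 2.21]{MV} it is the extension by zero of the pointed space $Y$. This gives (2).
\end{proof}

We call $Y^+$ a \emph{dilatation along $o$}. We write $C(\phi)$ for the homotopy cofibre of a map $\phi$.

\begin{lemma}\label{cone}
Let $X$ be a smooth affine variety. Let $\widetilde V$ be an affine bundle over a non-empty open set $V\subset\A^n$, and let $\phi:\widetilde V\to X$ be a morphism with graph $\gamma:\widetilde V\to X\times\widetilde V$. There are smooth affine varieties $X_1,X_2$, stably birational to $X$, such that
$$X_1\simeq C(\phi)\wedge(\Gm)_+,\qquad X_2\simeq C(\gamma)\wedge(\Gm)_+.$$
If $X$ is parametrised, then so is $X_1$.
\end{lemma}
\begin{proof}
Replace $X$ by a vector bundle over it so that its tangent bundle is trivial. Let $f_1,\dots,f_q$ define the complement of $V$, and put $h=\sum a_if_i(x)$ on $S=\A^{n+q}$. The affine variety $J=\{h=1\}$ is an affine bundle over $V$, and it maps to $\widetilde V$ over $V$. So we may assume $\widetilde V=J$. The map $(x,a,u)\mapsto(x,ua)$ identifies $J\times\Gm$ with $S^\circ$.

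Let $X_2$ be a dilatation of $X\times S^\circ$ along the graph of $S^\circ\to J\to X$. Since $S$ is contractible, Lemma \ref{dil} gives its homotopy type.

Next dilate $X\times\Gm\times S^\circ$ along the graph of $\phi\times\mathrm{id}:S^\circ\to X\times\Gm$. Glue the result to $P=X\times\Gm\times S$ along $X\times\Gm\times S^\circ$. We get a prevariety which, by Lemma \ref{dil}, is the homotopy pushout of $X\times\Gm\leftarrow S^\circ\to S$. Let $X_1$ be an affine bundle over it with affine total space.

Suppose that $X$ is parametrised. For a point $(x,a)\in J$, the arc $u\mapsto(\phi(x,a),u,x,ua)$ in $P$ extends over $u=0$ through the section of the dilatation. So Lemma \ref{repair} applies to the projection $u:P\to\A^1$.
\end{proof}

\subsection{Removing the fundamental group}
We use the following results.
\begin{enumerate}
\item[(M1)] If $U$ is a dense open subset of a smooth variety $X$, then $X/U$ is $\A^1$-connected \cite[Lemma 6.1.4]{Mo1}.
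\item[(M2)] The sheaf $\pi_1$ of a pointed space is strongly $\A^1$-invariant. The higher homotopy sheaves, and all strongly $\A^1$-invariant abelian sheaves, are strictly $\A^1$-invariant. Sections of a strongly $\A^1$-invariant sheaf are determined on dense open sets and extend across codimension two \cite[Chapters 5 and 6]{Mo2}.
\item[(B1)] A compact motivic spectrum over $\C$ with zero motive is zero \cite{Ba1}.
\item[(B2)] In characteristic zero, $\PP^1$-stabilisation detects equivalences between $\A^1$-simply connected spaces which lie in the class generated under colimits by the spaces $S_+\wedge\Gm$, with $S$ smooth \cite[Theorem 1.3]{Ba2}.
\end{enumerate}

If $X$ is parametrised, the inclusion of some dense open set $U$ factors through an affine space. Thus $X$ is a homotopy retract of $X/U$, and $X$ is $\A^1$-connected by (M1).

\begin{lemma}\label{commute}
Let $X$ be a parametrised affine variety of dimension $d$. There are an open set $V\subset\A^{2d}$ with complement of codimension at least two, an affine bundle $\widetilde V\to V$ and a pointed morphism $\phi:\widetilde V\to X$ with the following property. If $\G$ is strongly $\A^1$-invariant and $\alpha:\pi_1(X)\to\G$ is trivial on $\pi_1(\widetilde V)$, then $\alpha$ has commutative image.
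\end{lemma}
\begin{proof}
Let $r:E\to X$ be split, where $E$ is an affine space. Let $s$ be a section over an affine open set $U$. Take the base point in $U$ and put $Z=X\setminus U$.

\textbf{Step 1:} We construct $\phi$. A general linear projection $X\to\A^d$ is \'etale at the generic points of $Z$ and maps $Z$ birationally to a hypersurface $Z'=\{f=0\}$. So it identifies the completed local rings at these points. Approximate $s$ in all these completions by one rational map $s':\A^d\dashrightarrow E$, and put $\rho=rs'$. For a close approximation, $\rho$ again induces isomorphisms of the completed local rings. Hence there is an open set $\Omega_1$, containing the generic points of $Z'$, on which $\rho$ is \'etale and on which $\rho^{-1}(Z)=Z'\cap\Omega_1$ maps isomorphically onto a dense open subset of $Z$.

Put $\Omega_0=\A^d\setminus Z'$ and $b=s\rho$. For large $N$ the map $r(b(x)+f(x)^Ne')$ is regular on $\Omega_1\times E$, and it equals $\rho(x)$ at $e'=0$. Let
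$$V=(\Omega_0\times\Omega_0)\cup(\Omega_1\times\Omega_0)\cup(\Omega_0\times\Omega_1).$$
Glue three trivial bundles with fibre $E$ by the substitutions $e=b(x)+f(x)^Ne'$ and $e=b(x')+f(x')^Ne''$. This defines $\widetilde V$, and $\phi=r(e)$ is regular on it.

\textbf{Step 2:} Let $\T$ be the pointed $\G$-torsor on $X$ given by $\alpha$. Trivialise $r^*\T$. Pulling back by $s$ gives a section $\tau$ of $\T$ over $U$, which we normalise at the base point. By hypothesis $\phi^*\T$ has a global section. On the first chart it differs from the trivialisation of $r^*\T$ by an element $g\in\G(\Omega_0\times\Omega_0)$. Restricting to $e'=0$ and to $e''=0$ shows that
$$\rho^*\tau(x)\,g(x,x')\quad\text{and}\quad\rho^*\tau(x')\,g(x,x')$$
extend over $\Omega_1\times\Omega_0$ and $\Omega_0\times\Omega_1$ respectively.

Fix $x_0\in\Omega_0(\C)$, normalise $g(x_0,x_0)=1$, and put $\mu(x)=g(x,x_0)$. Then $\rho^*\tau\cdot\mu$ extends over $\Omega_1$. So $\mu(x)^{-1}g(x,x')$ extends over $(\Omega_0\cup\Omega_1)\times\Omega_0$, hence over $\A^d\times\Omega_0$. It is therefore independent of $x$. In the same way $\mu(x')^{-1}g(x,x')$ is independent of $x'$. The second fact gives $g(x,x')=\mu(x')\mu(x)$. The first then gives
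$$\mu(x)\mu(x')=\mu(x')\mu(x).$$

\textbf{Step 3:} Suppose that $c\in\G(S)$ commutes with $\mu$ in $\G(\Omega_0\times S)$. Consider the automorphism $\tau\mapsto\tau c$ of $\T$ over $U\times S$. Its pullback by $\rho$ sends $\rho^*\tau\cdot\mu$ to $\rho^*\tau\cdot\mu c$, so it extends over $\Omega_1\times S$. By Nisnevich descent the automorphism extends over $(U\cup\rho(\Omega_1))\times S$, and by (M2) over $X\times S$. Thus $c$ centralises the image of $\alpha$.

By Step 2 this applies to $c=\mu$. Hence every section of the image of $\alpha$ commutes with $\mu$, and so centralises that image.
\end{proof}

\begin{theorem}\label{criterion}
Let $X$ be a parametrised affine variety with $\widetilde M(X)=0$. Then $X$ is stably birational to a smooth affine $\A^1$-contractible variety.
\end{theorem}
\begin{proof}
Take $\phi$ from Lemma \ref{commute} and let $Q$ be the cofibre of its graph. By Lemma \ref{cone} it is enough to show that $Q$ is contractible. The spaces $X$, $\widetilde V$ and $Q$ are $\A^1$-connected.

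\textbf{Step 1:} The reduced cohomology of $Q$ with strictly $\A^1$-invariant coefficients is zero. Indeed, $X$ is a retract of some $X/U$. By purity $X/U$ has a finite filtration whose quotients are Thom spaces of positive rank. Rotating the cofibre sequences shows that a high simplicial suspension $\Sigma^kX$ lies in the class of (B2). By (B1) and (B2) it is contractible. The graph is a section of $X\times\widetilde V\to\widetilde V$, so the $S^1$-suspension spectrum of $Q$ is that of $X\wedge\widetilde V_+$. This spectrum is zero.

\textbf{Step 2:} Put $\G=\pi_1(Q)$. We have homomorphisms $\alpha:\pi_1(X)\to\G$ and $\beta:\pi_1(\widetilde V)\to\G$ with commuting images, and $\alpha\phi_*\cdot\beta=1$. The cofibre sequence shows that a homomorphism from $\G$ to a strongly $\A^1$-invariant sheaf is determined by its composites with $\alpha$ and $\beta$, hence by its composite with $\alpha$.

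It follows that a section $c\in\G(S)$ which centralises the image of $\alpha$ is central. To see this, compare the constant homomorphism from $\G$ to $\underline{\mathrm{Hom}}(S,\G)=\pi_1\underline{\mathrm{Hom}}(S,B\G)$ with its conjugate by $c$. In particular $\beta$, and therefore $\alpha\phi_*$, takes values in the centre $\mathcal Z$ of $\G$.

\textbf{Step 3:} The sheaf $\mathcal Z=\pi_1(\underline{\mathrm{Hom}}(B\G,B\G),\mathrm{id})$ is strictly $\A^1$-invariant by (M2). In the fibre sequence $B\G\to B(\G/\mathcal Z)\to K(\mathcal Z,2)$, the fibre and the connected base are $\A^1$-local. Hence so is the total space \cite[Section 2.2]{AWW}. Thus $\G/\mathcal Z$ is strongly $\A^1$-invariant.

By Lemma \ref{commute} the image of $\pi_1(X)$ in $\G/\mathcal Z$ is commutative. The argument of Step 2 shows first that this image is central, and then that every section of $\G/\mathcal Z$ is central. Now Step 1 gives $\G/\mathcal Z=1$. So $\G$ is abelian, and Step 1 gives $\G=1$. A first non-zero higher homotopy sheaf of $Q$ would also contradict Step 1. Therefore $Q$ is contractible.
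\end{proof}

\section{$\A^1$-contractible models of torus bundles}

In this section we verify the hypotheses of Theorem \ref{criterion} for a model of a bundle of four tori (Theorem \ref{model}). We first treat a single torus.

Put $p=23$. Fix a primitive $p$-th root of unity $\zeta$ and a cyclic group $C$ of order $p$. Let $\ell$ be a prime and let $m$ have order $p$ in $\F_\ell^\times$. The group $C$ permutes the coordinates $v_j$, $j\in\Z/p$, of $\V=\A^p$ cyclically. Let $a\in\mu_\ell$ act by $v_j\mapsto a^{m^j}v_j$. This action is normalised by $C$, so $C$ acts on
$$T=\Gm^p/\mu_\ell\ \subset\ L=(\V\setminus0)/\mu_\ell.$$
The diagonal line of $\V$ has $\ell$ distinct translates. Its image in $L$ is a closed curve $\Lambda\cong\Gm$ on which $C$ acts trivially. Put $L^\circ=L\setminus\Lambda$.

For a unit $t$, a subscript $t$ denotes the twist by the $C$-torsor of $p$-th roots of $t$. We identify $\V_t$ with the algebra $\OO[z]/(z^p-t)$. An element $v$ of it has coordinates $v(\zeta^jt^{1/p})$.

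\subsection{A model with torsion motive}

\begin{lemma}\label{Y}
There is a smooth affine $C$-variety $Y$ with an equivariant morphism to $L$, which is an affine bundle over $L^\circ$, such that:
\begin{enumerate}
\item $\widetilde M(Y_t)[1/\ell]=0$ over every field $F\supset\C$ and for every $t\in F^\times$;
\item the $C$-invariant summand of $M(Y;\F_\ell)$ is $\F_\ell$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\gamma$ be the coordinate on the diagonal line. For large $N$ the function equal to $\gamma^N(\gamma-1)$ on each translate is regular on the union of the translates. Extend it and average, to get a polynomial $g$ invariant under $\mu_\ell$ and $C$. Let $\Phi$ be a finite-dimensional $C$-stable space of generators of the ideal of $\overline\Lambda$ in $\V/\mu_\ell$. Put
$$Y=\{(v,v',f)\in\V\times\V^*\times\Phi:\ \langle v,v'\rangle=1,\ f(v)=g(v)\}/\mu_\ell.$$
This is an affine bundle over $L^\circ$. Since $g|_\Lambda$ has a single simple zero, $Y$ is smooth, $Y\to L$ is transversal to $\Lambda$, and the preimage of $\Lambda$ is an affine space. Comparing the two Gysin triangles gives an equivariant triangle
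$$M(Y)\to M(L)\xrightarrow{\ \delta\ }\widetilde M(\Lambda)(p-1)[2p-2]=\Z(p)[2p-1].$$
The same triangle exists for every twist.

The composite of $\delta$ with $\widetilde M(\V_t\setminus0)=\Z(p)[2p-1]\to\widetilde M(L_t)$ is an integer, which can be computed on complex points. It is $\pm\ell$, since each of the $\ell$ lines contributes one. After inverting $\ell$, the map $\widetilde M(\V_t\setminus0)\to\widetilde M(L_t)$ is therefore split injective. It is split surjective by transfer. Hence $\delta$ is an isomorphism on $\widetilde M(L_t)[1/\ell]$, which proves (1). The covering has degree $\ell$, so we also see that $\delta$ realises to a generator of $H^{2p-1}(L(\C),\Z)$.

Let $u\in H^{1,1}(L,\F_\ell)$ be the class of the $\mu_\ell$-torsor $\V\setminus0$, and let $x$ be its Bockstein. For odd $\ell$ and smooth $S$, the motivic cohomology of $S\times B\mu_\ell$ is $H^{*,*}(S,\F_\ell)[[u,x]]/(u^2)$ \cite[Theorem 6.10]{Vo}. The Euler class of $\V$ is a unit times $x^p$. So the classes $u^ex^j$, with $e\le1$ and $j<p$, decompose $M(L;\F_\ell)$ into Tate motives. A generator of $C$ multiplies $u^ex^j$ by $m^{\pm(e+j)}$. The invariant summand is thus $\F_\ell\oplus\F_\ell(p)[2p-1]$. As $\delta$ is invariant and non-zero modulo $\ell$, it is an isomorphism on the second term. This proves (2).
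\end{proof}

The class of $z$ is a section of $L_t^\circ$ over $\Gm=\operatorname{Spec}\C[t^{\pm1}]$. Lift it to a section $o$ of $Y_t$. Let $\Y\to\A^1$ be a dilatation along $o$. Put $N^\circ=\{(t,w)\in\A^2:t\ne w^p\}$.

We need a supply of torsors. Choose integers $\theta_j\equiv m^j\pmod\ell$ with $\sum\theta_j=0$. Define $\psi:\Gm^p\to T$ by
$$\psi(x)=\Big(\prod_i y_i^{\theta_{j-i}}\Big)_j,\qquad\text{where } y_i^\ell=x_i.$$
This is independent of the roots $y_i$, is $C$-equivariant, and is trivial on the diagonal. It induces a homomorphism $\psi:\V_t^\times\to T_t$. The \emph{class} of a point of $L_t(F)$ is the class of its preimage in $\V_t$, a torsor under $(\mu_\ell)_t$. Over any field $F\supset\C$ we have:
\begin{enumerate}
\item[(a)] A point of $L_t(F)$ with the same class as $\psi(x)$ is $g\psi(x)$ for some $g\in\V_t(F)$.
\item[(b)] Every class is the class of some $\psi(x)$.
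\item[(c)] If $t$ is a $p$-th power, the class of $\psi(x)$ in $F^\times/F^{\times\ell}$ is $\prod x_i^{\theta_{-i}}$.
\end{enumerate}
For (a) take the ratio of lifts which correspond under an isomorphism of the two torsors. Statement (c) is the formula for the coordinate $j=0$. For (b), the class of $\psi(x)$ is the image of the Kummer class of $x$ under an equivariant surjection $\mu_\ell^p\to\mu_\ell$. This surjection splits because $\ell\ne p$, and Hilbert's Theorem 90 applies.

\begin{lemma}\label{family}
\begin{enumerate}
\item $\widetilde M(\Y;\F_\ell)=0$.
\item For every smooth variety $S$ over $\A^1$, the map $M(\Y\times_{\A^1}S)\to M(S)$ is an isomorphism after inverting $\ell$.
\item There is a morphism $\alpha:N^\circ\to\Y$ over $\A^1$ with $\alpha(t,0)=o(t)$. Over $t\neq0$ it lies above a section of $L_t^\circ$ of the form $g\,\psi(z-w)$.
\end{enumerate}
\end{lemma}
\begin{proof}
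Over $t\ne0$ the variety $\Y$ is $(\Gm\times Y)/C$. The group $C$ acts trivially on $M(\Gm;\F_\ell)$, since its action is unipotent and $p\ne\ell$. By Lemma \ref{Y}(2) the projection of this quotient to the base $\Gm$ is an isomorphism on motives modulo $\ell$. Now Lemma \ref{dil} gives (1). Statement (2) holds on each fibre by Lemma \ref{Y}(1). It follows in general because a constructible motive over $S$ which vanishes at all points is zero, by localisation and continuity \cite{CD}.

For (3) put $R=\OO(N^\circ)$. Its $t$-adic completion is $\widehat R=\C[w^{\pm1}][[t]]$. Taking roots by the binomial series shows that $\psi(z-w)=\psi(1-z/w)$ is the image of a unit $\eta$ of $\widehat R[z]/(z^p-t)$. On $w=0$ the element $\psi(z)$ is the image of a constant $\eta_0$. Since $t$ and $w$ are comaximal in $R$, we can choose $g\in R[z]/(z^p-t)$ with
$$g\equiv z\eta^{-1}\pmod{t^N},\qquad g\equiv z\eta_0^{-1}\pmod w.$$
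Add $t^Nwg'$ to $g$, where $g'$ is a general polynomial in $z$ of degree less than $p$. The variety $N^\circ$ is a surface, and the lines to be avoided have codimension $p-1>2$. So $g\psi(z-w)$ now takes values in $L_t^\circ$ over $t\ne0$.

Pull back the affine bundle $Y_t$ to $\V_t$. It has a section extending $o$ on an affine neighbourhood of the section $z$. Evaluate this section at $g\eta\equiv z\pmod{t^N}$. For large $N$ we obtain a lift of $g\psi(z-w)$ over $\widehat R[1/t]$ at which the generators of $\OO(\Y)$ have values in $\widehat R$. This is a $t$-adically open condition. The lifts over $R[1/t]$ which equal $o$ on $w=0$ are dense among all lifts, because $w$ is a unit of $\widehat R$. So one of them satisfies the condition. It extends over $N^\circ$, since $\widehat R\cap R[1/t]=R$.
\end{proof}

Dilate $\Y\times_{\A^1}N^\circ$ along $\alpha$, to get a scheme over $\A^2$. Glue it to $\Y\times\A^1$ over $N^\circ$. The result is a prevariety $\W$, smooth over the $t$-line. The divisor $D=\W\setminus(\Y\times\A^1)$ is a trivial affine space bundle over $\{t=w^p\}$, so it is an affine space.

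Restrict to $w=0$ the section $o$ and the section of the dilatation. They agree for $t\ne0$, so they define a morphism to $\W$ from the $t$-line with doubled origin. This morphism is transversal to $D$, and the preimage of $D$ is the second origin.

\begin{lemma}\label{W}
For every field $F\supset\C$ and every $t\in F^\times$, the fibre $\W_t$ is parametrised and stably birational to $T_t$.
\end{lemma}
\begin{proof}
The second claim is clear from the construction. Let $P$ be the variety of quadruples $(x,g,y,w)$, where $x\in\V_t^\times$, $g\in\V_t$, $w\in\A^1$ and $y\in Y_t$ lies above $g\psi(x)\in L_t^\circ$. The generic fibre of $x:P\to\V_t$ is parametrised by Lemma \ref{basic}. Put $\rho=(y,w):P\to\W_t$. The generic fibre of $\rho$ is irreducible and finite over $\V_t^\times$. By (a) and (b) it has a rational point. It then has one above $xx'^\ell$ for every rational $x'$. So $\rho$ is split.

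We check the hypothesis of Lemma \ref{repair}. For a divisor meeting $\V_t^\times$ it holds by Hensel's lemma. Along any other divisor $Z$ exactly one geometric coordinate of $x$ vanishes. So $\widehat\OO_Z$ contains a $p$-th root $w_0$ of $t$ such that $x_0=x(w_0)$ is a uniformiser and the other $x_i$ are units. Take $w=w_0-cx_0$ with $c$ a unit. By (c), the class of $\psi(x)$ is $x_0$ times a unit. The class of $\psi(z-w)$ is $cx_0$ times a unit whose residue does not depend on $c$. Choose $c$ so that the two classes agree. By (a) there is a $\widehat K_Z$-point $(x,g,\alpha(t,w),w)$ of $P$. Its image extends over $\widehat\OO_Z$ through the section of the dilatation.
\end{proof}

\subsection{The product of four tori}
Take pairs $(\ell_i,m_i)$, $1\le i\le4$, with distinct primes $\ell_i$. They give $T_i$, $\Y_i$, $\W_i$ and $D_i$ as above.

\begin{theorem}\label{model}
Let $\lambda_i,\nu_i$ be linear forms on $\C^4$. Suppose that $\lambda_1,\dots,\lambda_4$ are independent, and that $\lambda_i,\nu_i,\lambda_j,\nu_j$ are independent whenever $i\ne j$. Let $\varphi$ be a non-zero rational function on $\A^3$, and put $t_i=\varphi\lambda_i/\nu_i$. Then the total space of the torus $\prod_i(T_i)_{t_i}$, over a dense open subset of $\A^3\times\PP^3$, is stably birational to a smooth affine $\A^1$-contractible variety.
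\end{theorem}
\begin{proof}
\textbf{Step 1:} Put $H=\A^3\times\A^4$. Let $h$ be the product of the numerator and the denominator of $\varphi$, and put $H_i=\{h\nu_i\ne0\}$. Pull back $\Y_i$ by $t_i:H_i\to\A^1$, and let $\mathbf Y_i\to H$ be a dilatation along $o$. Glue $\mathbf Y_i\times\A^1$ to the pullback of $\W_i$ along their common open subset over $H_i$. We get a prevariety $\mathbf W_i$, smooth over $H$. The complement of $\mathbf Y_i\times\A^1$ in it is the smooth divisor $\mathbf D_i=D_i\times_{\A^1}H_i$.

Let $X$ be the open subset of $\mathbf W_1\times_H\dots\times_H\mathbf W_4$ where at most one coordinate lies in its divisor $\mathbf D_i$. It is stably birational to the total space in the statement.

Let $R_i$ be $H$ with a second copy of $H_i$ glued along $t_i\ne0$. The line with doubled origin gives a morphism $R_i\to\mathbf W_i$. Let $R$ be the preimage of $X$ in the fibre product of the $R_i$. It consists of $H$ and of four disjoint new divisors, isomorphic to $\{t_i=0\}\subset H_i$. The morphism $R\to X$ is transversal to the four divisors of $X$.

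\textbf{Step 2:} We claim that $M(R)\to M(X)$ is an isomorphism. By the Gysin triangles it suffices to treat the open strata and the four divisors separately. We may also take coefficients in $\mathbb Q$ or in a finite prime field.

The function $t_i$ is a coordinate in a product decomposition $H_i=\A^1\times H_i'$. So $\mathbf D_i=D_i\times H_i'$, and $\{t_i=0\}\to\mathbf D_i$ is an equivalence. It remains to show that the projections
$$\mathbf Y_1\times_H\dots\times_H\mathbf Y_4\to H,\qquad \mathbf D_i\times_H\prod_{j\ne i}\mathbf Y_j\to\mathbf D_i$$
induce isomorphisms on motives, all products being over $H$.

By Lemmas \ref{dil} and \ref{family}(2) we can omit every factor $\mathbf Y_j$ for which $\ell_j$ is invertible. At most one factor remains. So it is enough to consider $\mathbf Y_j\times_HS\to S$ modulo $\ell_j$, where $S=H$ or $S=\mathbf D_i$ with $i\ne j$. The hypothesis on the linear forms gives $S\times_HH_j=\A^1\times S'$, with $t_j$ as the first coordinate. By Lemma \ref{dil} the cofibre of the section has motive $\widetilde M(\Y_j;\F_{\ell_j})\otimes M(S')$. This is zero by Lemma \ref{family}(1).

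\textbf{Step 3:} The prevariety $X$ is parametrised. Indeed, over $\C(H)$ take the product of the four parametrisations of Lemma \ref{W}. The preimage of the locus removed in Step 1 has codimension at least two. So the generic fibre of $X\to H$ is parametrised by Lemma \ref{basic}. Since $X\to H$ has a section, Lemma \ref{repair} applies.

\textbf{Step 4:} Let $X'\to X$ be the $\Gm^4$-torsor of the four divisors, and let $R'\to R$ be its pullback. As $H$ is an affine space, the four new divisors form a basis of $\mathrm{Pic}(R)$. So $X'$ is parametrised by Lemma \ref{torsor}. The Gysin triangles of the line bundles and Step 2 give $M(R')\cong M(X')$.

The torsor of the second origin over the line with doubled origin is $\A^2\setminus0$, with projection $(a,b)\mapsto ab$. The $\lambda_i$ are coordinates on $\A^4$. So the substitution $\lambda_i=a_ib_i$ identifies $R'$ with an open subset of $\A^3\times\A^8$.

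Take an affine bundle over $X'$ with affine total space, and pull it back to $R'$. Lemma \ref{cone} gives a parametrised affine variety $X_1$, stably birational to $X$, with $\widetilde M(X_1)=0$. We conclude by Theorem \ref{criterion}.
\end{proof}

\section{Stable birational types of the models}

In this section we choose the data of Theorem \ref{model} and distinguish the resulting varieties (Theorem \ref{main}). Let $K$ be $\C$ or $\C(y)$. An element of $\Z[\SB_{\C(y)}]$ is \emph{constant} if it comes from $\Z[\SB_\C]$. For a subfield $k\subset\C$, ``defined over $k$'' means defined over $k$ or $k(y)$ respectively. We write $\chi$ for the Euler characteristic of the structure sheaf of a smooth projective model.

For a field $F$ of characteristic zero, the motivic volume is a ring homomorphism from $\Z[\SB]$ of the field $\bigcup_nF((\epsilon^{1/n}))$ to $\Z[\SB_F]$. Consider a strictly semistable proper model, and let $E_J$ be the intersections of the components of its special fibre. The volume sends the class of the generic fibre to $\sum_{J\neq\emptyset}(-1)^{|J|-1}[E_J]$ \cite[Theorem 2.4.2, Corollary 3.1.4]{NS}.

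\begin{lemma}\label{sp}
Let $\epsilon\in\C$ be transcendental over a subfield $k$. There are ring endomorphisms $\spe$ of $\Z[\SB_\C]$ and $\Z[\SB_{\C(y)}]$ which commute with base change, fix the classes defined over $k$, preserve $\chi$ on $\Z[\SB_\C]$, and have the following property.

Let $(f,g):\Pi\dashrightarrow\A^2_K$ be dominant with geometrically integral generic fibre, and defined over $k_0\subset k$. Let $b,b'\in k$ be algebraically independent over $k_0$. Then
$$\spe\,[(f-b)(g-b')=\epsilon]=[f=b]+[g=b']-[f=b,\ g=b'].$$
\end{lemma}
\begin{proof}
Enlarge $k$ so that it is algebraically closed and $\C$ is algebraic over $k(\epsilon)$. Embed $\C$ in the field of Puiseux series over $k$. Let $\spe$ be the motivic volume for $F=k$ or $F=k(y)$, followed by base change to $K$. It preserves $\chi$ by semistable reduction and flatness.

Choose a smooth projective model of $\Pi$ on which $f$ and $g$ are morphisms to $\PP^1$. By generic smoothness the three subvarieties on the right are smooth and geometrically connected, and the first two meet transversally in the third. So the equation on the left defines a strictly semistable model.
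\end{proof}

The class group $\mathrm{Cl}$ of $\Z[\zeta]$ has order three, and each class contains infinitely many primes of degree one. Choose primes $\mathfrak l_i=(\ell_i,\zeta-m_i)$, $1\le i\le4$, in the same non-trivial class, with distinct $\ell_i\ne p$. This fixes the tori $T_i$.

Let $g_1,\dots,g_4$ be ratios of linear forms on $\C^4$. Choose numbers $b_s,b_s',\epsilon_s$ for $s=2,3,4$. We take these numbers and the coefficients of the eight forms to be algebraically independent. Put
$$f_1=g_1,\qquad f_s=b_s+\frac{\epsilon_s}{g_s-b_s'}\quad(s=2,3,4).$$
Then $f_i=\lambda_i/\nu_i$, where the linear forms satisfy the hypotheses of Theorem \ref{model}. Let $\mathcal X$ be the total space of the torus $\prod_i(T_i)_{yf_i}$ over a dense open subset of $\PP^3_{\C(y)}$.

\begin{proposition}\label{nonconstant}
Let $n\ge1$ and let $Y$ be a rationally connected complex variety. Then $[Y][\mathcal X]^n$ is not constant.
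\end{proposition}
\begin{proof}
Put $K=\C(y)$. Let $\tau_i$ be the class of the $K$-torus $(T_i)_y$. Let $W_i$ be the total space of $(T_i)_t$ over the $t$-line. It is unirational and defined over $\overline{\mathbb Q}$. Let $w_i$ be its class, which is constant.

\textbf{Step 1:} Let $\Lambda_s\cong\PP^{s-1}$ be the linear space $\{g_j=b_j'\text{ for }j>s\}$. Let $\mathcal X_s$ be the total space of the first $s$ tori over $\Lambda_s$, and let $P_s$ be that of the first $s-1$ tori. Thus $\mathcal X_4=\mathcal X$. Also $[\mathcal X_1]=\tau_1$, because complex numbers are $p$-th powers. The map $(f_1,\dots,f_{s-1})$ is birational on $\Lambda_s$, so $[P_s]=w_1\cdots w_{s-1}$.

For $s\geq2$, the variety $\mathcal X_s$ is birational to the hypersurface $(t/y-b_s)(g_s-b_s')=\epsilon_s$ in $W_s\times P_s$. Apply Lemma \ref{sp} to $\epsilon_s$, with $k$ generated over $\overline{\mathbb Q}$ by the other parameters. We get
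$$\spe_s[\mathcal X_s]=\tau_s\,w_1\cdots w_{s-1}+(w_s-\tau_s)[\mathcal X_{s-1}].$$
So the composite $\sigma=\spe_2\spe_3\spe_4$ satisfies
$$\sigma[\mathcal X]=\prod_{i=1}^4w_i-\prod_{i=1}^4(w_i-\tau_i).$$

\textbf{Step 2:} We define an additive map $\Theta:\Z[\SB_K]\to\Z[\mathrm{Cl}]$. Let $X$ be smooth, projective and geometrically integral. Let $N$ be the lattice of invariants of $\mathrm{Gal}(\overline K/K(y^{1/p}))$ in $\mathrm{NS}(X_{\overline K})/\text{torsion}$. Then $N/N^C$ is a projective $\Z[\zeta]$-module. Let $\mathrm{st}(X)\in\mathrm{Cl}$ be its Steinitz class. Permutation lattices give the trivial class, so $\mathrm{st}(X)$ is a stable birational invariant by weak factorisation. Put $\Theta[X]=\chi(X)\,\mathrm{st}(X)$, and send the classes which are not geometrically integral to zero.

On constant elements $\Theta$ is the integer $\chi$. If $X'$ is geometrically rationally connected, then $\chi(X')=1$ and the N\'eron--Severi group of $X\times X'$ is the direct sum of those of the factors. So $\Theta(\xi[X'])=\Theta(\xi)\Theta[X']$ for all $\xi$.

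The character lattice of $T_i$ is the ideal $I_i\subset\Z[C]$ of index $\ell_i$ whose image in $\Z[\zeta]$ is $\mathfrak l_i$. It is projective, since $\ell_i\ne p$. A smooth equivariant compactification of $(T_i)_y$ gives an exact sequence of lattices
$$0\to I_i\to P\to\mathrm{Pic}\to0,$$
with $P$ a permutation lattice. The sequence splits, as one sees by dualising. Since $I_i/I_i^C\cong\mathfrak l_i$, we get $\Theta(\tau_i)=c$, where $c=[\mathfrak l_i]^{-1}$ has order three.

\textbf{Step 3:} The element $\sigma[Y]$ is constant and has $\chi=1$. Hence
$$\Theta\big(\sigma([Y][\mathcal X]^n)\big)=\big(1-(1-c)^4\big)^n.$$
The trivial character of $\mathrm{Cl}$ sends this to $1$. The character $c\mapsto\omega$, where $\omega$ is a primitive cube root of unity, sends it to $(1-9\omega^2)^n\ne1$. So it is not an integer. As $\sigma$ preserves constant elements, $[Y][\mathcal X]^n$ is not constant.
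\end{proof}

\begin{theorem}\label{main}
For every sufficiently large $d$ there is a family $(X_\epsilon)_{\epsilon\in\mathcal E}$ of smooth affine $\A^1$-contractible complex varieties of dimension $d$, with $\mathcal E$ of the cardinality of the continuum, such that:
\begin{enumerate}
\item The classes $[X_\epsilon]$ are algebraically independent in $\Z[\SB_\C]$. In particular no $X_\epsilon$ is stably rational, and no two are stably birational.
\item There is no variety $Y$ for which $X_\epsilon\times Y$ is rational.
\end{enumerate}
\end{theorem}
\begin{proof}
\textbf{Step 1:} Choose $b,b'\in\C$ and a set $\mathcal E\subset\C$ of the cardinality of the continuum, all algebraically independent over a countable field of definition of $\mathcal X$. On $\A^3$, with coordinates $y,\xi,\eta$, put
$$f=\eta^2-\xi^3-y^7,\qquad\varphi_\epsilon=y+b'+\frac{\epsilon}{f-b}.$$
Let $X_\epsilon$ be the variety given by Theorem \ref{model} for $\varphi_\epsilon$. It is stably birational to the total space of $\varphi_\epsilon^*\mathcal X$. The data for different $\epsilon$ are conjugate under automorphisms of $\C$, so we may take all the $X_\epsilon$ of the same dimension. Products with affine spaces give all larger dimensions.

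\textbf{Step 2:} Let $\mathcal X^{\mathrm{tot}}$ be the total space of $\mathcal X$ over the $y$-line. Tori are unirational, so $\mathcal X^{\mathrm{tot}}$ and all the $X_\epsilon$ are unirational. The surface $\{f=b\}$ is birational to an elliptic K3 surface $Z$ over the $y$-line, with a section. Put $A=[Z\times\mathcal X^{\mathrm{tot}}]$. Let $B$ be the class of the total space of $(y+b')^*\mathcal X$ over $Z$.

Let $g$ be a new coordinate, and let $\Pi$ be the total space of $(y+g)^*\mathcal X$ over $\A^3\times\A^1$. Apply Lemma \ref{sp} to $\epsilon$, with $k$ containing all the other parameters, including $\mathcal E\setminus\{\epsilon\}$. We get
\begin{equation}\label{vol}
\spe[X_\epsilon]=[\mathcal X^{\mathrm{tot}}]+(A-B).
\end{equation}

\textbf{Step 3:} Let $Y$ be rationally connected and $n\ge1$. We claim that $[Y]A^n\ne[Y]B^n$. Both classes are represented by fibrations over $Z^n$ with rationally connected fibres, and $Z^n$ is not uniruled. So a stable birational equivalence between them induces a birational automorphism of $Z^n$. The generic fibre of the second fibration is then stably birational, over $\C(Z^n)$, to the complex variety $Y\times(\mathcal X^{\mathrm{tot}})^n$.

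Embed the section of $Z$ diagonally in $Z^n$. Both fibrations have smooth projective models over the local ring at the generic point of this curve. Apply the motivic volume successively along a regular system of parameters. We find that $[Y][\mathcal X]^n$ is constant, contrary to Proposition \ref{nonconstant}. This proves the claim.

It follows that $[Y](A-B)^n\ne0$ for every $n$. Otherwise we could take $n$ to be a power of two, and reduction modulo two would give $[Y]A^n=[Y]B^n$.

\textbf{Step 4:} Grade $\Z[\SB_\C]$ by the dimension of the base of the maximal rationally connected fibration. This is a ring grading because that base is not uniruled \cite{GHS}. The two terms in \eqref{vol} have degrees $0$ and $2$.

Monomials in the $[X_\epsilon]$ are basis elements of $\Z[\SB_\C]$. So for (1) it suffices to show that distinct monomials are different. Suppose that
$$[X_\epsilon]^n[Y]=[X_\epsilon]^{n'}[Y'],$$
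where $Y$ and $Y'$ are products of other members of the family. The map $\spe$ fixes $[Y]$ and $[Y']$. By Step 3 the images of the two sides have top degrees $2n$ and $2n'$. Hence $n=n'$, which proves (1).

If $X_\epsilon\times Y$ were rational, then \eqref{vol} would be a unit. The components of positive degree of a unit in a graded commutative ring are nilpotent. But $A-B$ is not nilpotent by Step 3. This proves (2).
\end{proof}

\begin{corollary}
In every sufficiently large dimension there are uncountably many stable birational types of topologically contractible smooth affine complex varieties. In particular the generalised van de Ven question has a negative answer.
\end{corollary}
\begin{proof}
Complex realisation sends $\A^1$-weak equivalences to weak equivalences \cite[Section 3.3]{MV}. So each manifold $X_\epsilon(\C)$ is contractible.
\end{proof}

\end{document}
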